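\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thma}{Theorem}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Zs}{Z^{\mathrm{s}}}
\DeclareMathOperator*{\Res}{Res}

\begin{document}
\title[Zeta Function of Simple Multicurves]{Zeta Function of Simple Multicurves and Meromorphic Continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the zeta function formed from the lengths of the simple multicurves on a hyperbolic surface of finite area continues meromorphically to the complex plane. Its poles lie at finitely many even integers, and the averages of its residues over moduli space give all the coefficients of Mirzakhani's counting polynomial. On a once-punctured torus, this also continues the zeta function of the simple closed geodesics.
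\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a complete, oriented hyperbolic surface of finite area, with genus $g$ and $n$ cusps. Put $k := 3g-3+n$ and $d := 2k$, and suppose that $k \ge 1$. The lengths of the closed geodesics on $X$ are tied to the Laplacian by the Selberg trace formula, which continues the Selberg zeta function to the whole plane. The \emph{simple} closed geodesics are a thin subset, whose number grows only polynomially with the length \cite{BS85}. No trace formula is known for them.

A better model for this subset is a flat torus. There the multiples of simple closed curves are the lattice vectors up to sign, and their lengths form the Epstein zeta function. On $X$, the lattice vectors are replaced by \emph{multicurves}. These are the formal sums $\gamma = \sum a_i \gamma_i$ of disjoint simple closed geodesics with positive integral coefficients, and their length is $\ell_X(\gamma) := \sum a_i \ell_X(\gamma_i)$. Let $N_X(L)$ be the number of non-empty multicurves of length at most $L$, and define
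$$
Z_X(s) := \sum_{\gamma \neq 0} \ell_X(\gamma)^{-s}, \qquad \Re(s) > d.
$$
The poles of this function govern the lower order terms of $N_X(L)$ after smoothing. This leads to the following question.

\begin{question}
\label{q:main}
Does $Z_X(s)$ continue meromorphically to $\Cb$, and where are its poles?
\end{question}

The first case to be studied was the once-punctured torus. Zagier \cite{Zag82} counted Markov triples, which amounts to counting simple closed geodesics on the modular torus. McShane and Rivin \cite{MR95} then showed that every once-punctured torus has $c_X L^2 + O(L \log L)$ simple closed geodesics of length at most $L$. This continues $Z_X$ to $\Re(s) > 1$. The general asymptotic formula is due to Mirzakhani. Let $\Mc_{g,n}$ be the moduli space, with the Weil--Petersson measure $dX$.

\begin{thma}[Mirzakhani \cite{Mir07, Mir08}]
\label{thma:Mir}
There is a continuous function $B > 0$ on $\Mc_{g,n}$ such that $N_X(L) \sim B(X) L^d$. Moreover,
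$$
\int_{\Mc_{g,n}} N_X(L)\, dX = p_1 L^2 + p_2 L^4 + \dots + p_k L^{2k},
$$
where every $p_j$ is positive and $p_k$ is the integral of $B$.
\end{thma}

\begin{rmk}
Mirzakhani states the integration formula for one topological type of multicurve at a time. We recall the sum over all types in section \ref{subsec:WP}. See also \cite{DGZZ21, ABC23}.
\end{rmk}

The length function is Lipschitz in Dehn--Thurston coordinates, so a lattice point count gives $N_X(L) = B(X)L^d + O(L^{d-1})$. For closed surfaces, Eskin, Mirzakhani and Mohammadi \cite{EMM22} obtained a small power saving in the much harder count of a single topological type. As far as we know, $Z_X$ has not been continued beyond $\Re(s) > d-1$, and $p_1, \dots, p_{k-1}$ have not been related to the count on an individual surface. Our first result answers Question \ref{q:main}.

\begin{thma}[Theorem \ref{thm:main}]
\label{thma:main}
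For every $X \in \Mc_{g,n}$, the function $Z_X(s)$ continues meromorphically to $\Cb$. Its poles are simple and belong to $\{2, 4, \dots, d\}$. It vanishes at every negative odd integer and grows polynomially in vertical strips.
\end{thma}

Put $B_j(X) := \frac{1}{2j} \Res_{s = 2j} Z_X(s)$, so that $B_k = B$. The second result identifies the averages of these residues.

\begin{thma}[Theorem \ref{thm:average}]
\label{thma:average}
For $1 \le j \le k$, the function $B_j$ is continuous and integrable on $\Mc_{g,n}$, with integral $p_j$. In particular, each of the $k$ possible poles occurs on a non-empty open set of surfaces.
\end{thma}

\begin{rmk}
Theorem \ref{thma:main} evaluates the smoothed count of multicurves up to an error $O(L^{-A})$ for every $A$ (see Corollary \ref{cor:count}). The main term is an even polynomial in $L$.
\end{rmk}

When $k = 1$, every multicurve is a multiple of one geodesic. The zeta function $\Zs_X(s)$ of the simple closed geodesics is then $Z_X(s)/\zeta(s)$, and it is also meromorphic on $\Cb$. For example, on a once-punctured torus we will find that
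$$
\Zs_X(0) = 1 - \frac{2}{3} \sum_{\gamma} \frac{\log \coth (\ell_X(\gamma)/2)}{\ell_X(\gamma)},
$$
where $\gamma$ runs over the simple closed geodesics. On the modular torus, the values of $2\cosh(\ell_X(\gamma)/2)$ are $3, 6, 15, 39, 87, \dots$ with multiplicities $3, 3, 6, 6, 6, \dots$, and $\Zs_X(0)$ is about $0.654$.

The continuation of the Epstein zeta function comes from Poisson summation, and uses that the norm is smooth away from the origin. The hyperbolic length is not smooth. Already for the punctured torus, its unit ball has a corner in every rational direction. However, McShane and Rivin observed that this ball is also extremely flat in the irrational directions.

We prove a quantitative form of this flatness for all surfaces. Up to a relative error $e^{-R}$, the length is linear on each of finitely many simplicial cones, whose generators have length polynomial in $R$. The main ingredient is that the number of strands following a given itinerary is piecewise linear in the coordinates. Bonahon \cite{Bon97} used such a formula on train tracks to differentiate length functions.

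On each cone we sum a geometric series, as in Shintani's method \cite{Shi76}. The exponential accuracy outweighs the polynomial size of the generators, so the Laurent coefficients of these sums converge as $R$ grows. Stanley's reciprocity \cite{Sta74} removes the odd coefficients. For Theorem \ref{thma:average}, the estimates must also be uniform as $X$ degenerates. This is why we measure the generators by their hyperbolic length, and treat long twists separately.

Two limitations should be noted. We do not improve the error term for the sharp count $N_X(L)$. Also, when $k \ge 2$, we do not continue the zeta function of a single topological type, such as the connected curves. It would be interesting to know whether that function has a natural boundary.

The paper is arranged as follows. Section \ref{sec:prelim} recalls the coordinates and the facts from hyperbolic geometry that we need. Section \ref{sec:lattice} treats lattice sums and involves no geometry. The main theorems are proved in section \ref{sec:zeta}, assuming Proposition \ref{prop:tame}. The proof of that proposition takes up section \ref{sec:three}.

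\section{Preliminary Facts}
\label{sec:prelim}

Unless we say otherwise, implied constants and the positive constants $c, C$ depend only on $g$, $n$ and any parameters shown as subscripts. In particular, they do not depend on $X$.

\subsection{Pants Decomposition}
\label{subsec:pants}
By Bers' theorem \cite[Chapter 5]{Bus92}, there is a constant $L_0 = L_0(g,n)$ such that $X$ has a geodesic pants decomposition whose cuffs $\alpha_1, \dots, \alpha_k$ have lengths $l_i \le L_0$. Fix any such decomposition and put
\begin{equation}
\label{eq:W}
W := 1 + \max_i \, \max(0, \log (1/l_i)).
\end{equation}
An \emph{orthogeodesic} will mean a simple geodesic arc in one of the pairs of pants that meets the boundary perpendicularly at both ends. Its endpoints are its \emph{feet}. Each pair of pants has at most six orthogeodesics, one in each isotopy class of essential simple arcs between geodesic boundary components. By the collar lemma and the formulas for right-angled hexagons and pentagons \cite[Chapters 2--4]{Bus92}, the length $h$ of any orthogeodesic satisfies
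\begin{equation}
\label{eq:h}
1 \ll h \ll W.
\end{equation}

\subsection{Dehn--Thurston Coordinates}
\label{subsec:DT}
Let $\Lambda \subset \Zb^k \times \Zb^k$ be the lattice of pairs $(m,t)$ such that $m_a + m_b + m_c$ is even for every pair of pants with boundary components $a, b, c$. Here we set $m_a = 0$ if $a$ is a cusp.

Let $(m,t) \in \Lambda$ with all $m_i \ge 0$. Up to isotopy, each pair of pants has a unique system of disjoint essential arcs with $m_a, m_b, m_c$ endpoints on its boundary components. The numbers of arcs from $a$ to itself and from $a$ to $b$ are
\begin{equation}
\label{eq:arcs}
\max\left(0, \tfrac{m_a - m_b - m_c}{2}\right), \qquad
\max\left(0, \min\left(m_a, m_b, \tfrac{m_a + m_b - m_c}{2}\right)\right).
\end{equation}
We call these the \emph{arc numbers}. We draw the arcs as close parallel copies of orthogeodesics. There are $|m| := \sum_i m_i$ arcs in all.

Orient each $\alpha_i$ and choose an origin on it that is not a foot. This identifies its universal cover with $\Rb$. If $m_i > 0$, number the lifted endpoints on the left side increasingly by $\Zb$, so that $0$ is the first one after the origin. Do the same on the right side. Then join the left endpoint $p$ to the right endpoint $p + t_i$ inside a thin annulus around $\alpha_i$. If $m_i = 0$, insert $|t_i|$ copies of $\alpha_i$. Call the result $\gamma(m,t)$.

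The Dehn--Thurston theorem \cite[\S 1.2]{PH92} says that every multicurve arises in this way. The only repetitions come from the sign of $t_i$ when $m_i = 0$. Other conventions shift $t_i$ by an integer depending on $m$, which does not affect this statement.

Put $\ell(m,t) := \ell_X(\gamma(m,t))$. The group $G := \{\pm 1\}^k$ acts on $\Lambda$ by changing the signs of the pairs $(m_i, t_i)$, and we extend $\ell$ to a $G$-invariant function on $\Lambda$. The multicurves, including the empty one, correspond to the $G$-orbits. For $I \subset \{1, \dots, k\}$, let $\Lambda_I$ be the sublattice where $m_i = t_i = 0$ for all $i \notin I$. Burnside's lemma gives, for $\Re(z) > 0$,
\begin{equation}
\label{eq:Burnside}
\Theta_X(z) := 1 + \sum_{\gamma \neq 0} e^{-z \ell_X(\gamma)} = 2^{-k} \sum_I \sum_{v \in \Lambda_I} e^{-z \ell(v)}.
\end{equation}
Note that $\Lambda_I$ has even rank $2|I|$.

By construction, $\gamma(m,t)$ is homotopic to a union of cuffs and of broken geodesics, which alternate between orthogeodesics and segments along cuffs. The \emph{signed length} $\delta$ of such a segment is the position in $\Rb$ of its right foot minus that of its left foot. The foot of the endpoint numbered $p$ lies within $l_i$ of $l_i p/m_i$. Hence every segment on $\alpha_i$ satisfies
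\begin{equation}
\label{eq:delta}
|\delta - l_i t_i/m_i| \le 2 l_i.
\end{equation}
Adding up the lengths of all pieces and using \eqref{eq:h}, we get
\begin{equation}
\label{eq:upper}
\ell(m,t) \ll \sum_i \left( W m_i + l_i |t_i| \right).
\end{equation}

\subsection{Liouville Measure}
\label{subsec:Liouville}
Let $\mu = (a-b)^{-2}\, da\, db$ be the invariant measure on the space of unoriented geodesics $\{a,b\}$ in the upper half-plane $\Hb$ (see \cite{Bon88}). Direct integration gives two facts.
\begin{itemize}
\item The geodesics that cross the axis of a translation of length $l$, taken modulo this translation, have measure $l$.
\item The geodesics that cross two lines at distance $\rho > 0$ have measure $2 \log \coth (\rho/2)$.
\end{itemize}

Consider an oriented component of $\gamma(m,t)$ made of $P \ge 1$ arcs. A lift of its broken geodesic to $\Hb$ crosses a sequence $(A_i)_{i \in \Zb}$ of lifts of cuffs. Each $A_i$ separates $A_{i-1}$ from $A_{i+1}$, and consecutive lines are at distance $\gg 1$ by \eqref{eq:h}. The deck transformation that preserves the lift and sends $A_i$ to $A_{i+P}$ is therefore a translation, and its axis crosses every $A_i$. It follows that
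\begin{equation}
\label{eq:lower}
\ell(m,t) \gg |m|.
\end{equation}
Let $U_i$ and $U'_i$ be the left and right arcs of $\partial \Hb$ between $A_i$ and $A_{i+1}$. For the oriented arc $\beta$ of the multicurve that lifts between $A_i$ and $A_{i+1}$, define
$$
F_0(\beta) := \mu(U_i \times U_i'), \qquad
F_j(\beta) := \mu(U_i \times U'_{i+j}) + \mu(U_{i+j} \times U'_i) \quad (j \ge 1).
$$

\begin{lemma}
\label{lemma:boxes}
The number $F_j(\beta)$ depends only on the lines $A_i, \dots, A_{i+j+1}$ up to orientation-preserving isometry, and $F_j(\beta) \ll e^{-cj}$ for $j \ge 2$. If no component of $\gamma(m,t)$ is a cuff, then
$$
\ell(m,t) = \frac{1}{2} \sum_{\beta} \sum_{j \ge 0} F_j(\beta),
$$
where $\beta$ runs over the $2|m|$ oriented arcs.
\end{lemma}

\begin{proof}
The first claim is the invariance of $\mu$. A geodesic counted by $F_j(\beta)$ crosses both $A_{i+1}$ and $A_{i+j}$, which are at distance $\gg j-1$. This gives the bound. Finally, the boxes $U_i \times U'_{i'}$ tile the set of geodesics crossing the axis. Each orbit of boxes under the translation has exactly one member with $0 \le \min(i,i') < P$. Summing over these gives the length of the component. The factor $\frac12$ accounts for its two orientations.
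\end{proof}

\subsection{Integration over Moduli Space}
\label{subsec:WP}
By Bers' theorem, $\Mc_{g,n}$ is covered by the images of finitely many regions
\begin{equation}
\label{eq:Bers}
0 < l_i \le L_0, \qquad 0 \le \tau_i \le l_i
\end{equation}
in Fenchel--Nielsen coordinates. In these coordinates the Weil--Petersson measure is $\prod_i dl_i\, d\tau_i$ \cite{Wol85}.

Let $\mathcal{O}$ be a mapping class group orbit of ordered $r$-tuples of distinct, disjoint simple closed geodesics, where $1 \le r \le k$. Mirzakhani \cite{Mir07, Mir08} proved that, for measurable $f \ge 0$,
$$
\int_{\Mc_{g,n}} \sum_{(\gamma_i) \in \mathcal{O}} f(\ell_X(\gamma_1), \dots, \ell_X(\gamma_r))\, dX
= \int_{\Rb_{>0}^r} f(x) V_{\mathcal{O}}(x)\, x_1 \cdots x_r\, dx.
$$
Here $V_{\mathcal{O}}$ is a polynomial of degree $k-r$ in $x_1^2, \dots, x_r^2$ with non-negative coefficients. For $r = 1$, all $k$ of its coefficients are positive. Take $z > 0$ and $f(x) = \prod_i \sum_{a \ge 1} e^{-z a x_i}$. Then a monomial $\prod_i x_i^{2b_i}$ contributes
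$$
\prod_i (2b_i+1)!\, \zeta(2b_i+2)\, z^{-2b_i - 2}.
$$
Dividing by $r!$ and summing over the finitely many orbits gives
\begin{equation}
\label{eq:average}
\int_{\Mc_{g,n}} (\Theta_X(z) - 1)\, dX = \sum_{j=1}^k (2j)!\, p_j\, z^{-2j}
\end{equation}
with all $p_j > 0$. This is the Laplace--Stieltjes transform of the identity in Theorem \ref{thma:Mir}.

\section{Asymptotics of Lattice Sums}
\label{sec:lattice}

\subsection{Tame Functions}
Let $M$ be a lattice of rank $\nu \ge 1$. Let $\ell: M \to \Rb$ be a function with $\ell(0) = 0$ and $\ell(v) > 0$ for $v \neq 0$, and put $\Theta(z) := \sum_{v \in M} e^{-z \ell(v)}$. A \emph{dissection} is a finite set of closed simplicial cones of dimension $\nu$ that cover $M \otimes \Rb$ and have disjoint interiors. Each cone comes with a choice of generators $u_1, \dots, u_\nu \in M$. The cones need not meet face to face.

\begin{defn}
\label{defn:tame}
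Let $\kappa, W \ge 1$ and $V > 0$. We say that $\ell$ is \emph{$(\kappa, W, V)$-tame} if
\begin{equation}
\label{eq:V}
\Theta(x) \le V x^{-\nu} \qquad (0 < x \le 1),
\end{equation}
and if for every $R \ge 1$ there is a dissection, with a linear form $\lambda_\sigma$ for each of its cones $\sigma$, such that
\begin{enumerate}[(a)]
\item $|\ell(v) - \lambda_\sigma(v)| \le e^{-R} \ell(v)$ for all $v \in \sigma \cap M$,
\item $\ell(u) \le \kappa W R^{\kappa}$ for every chosen generator $u$ of $\sigma$.
\end{enumerate}
\end{defn}

In this section $\ell$ is tame, and implied constants depend only on $\nu$, $\kappa$ and the subscripts shown. For $\Re(z) > 0$, we write $\eta(z) := |z|/\Re(z) \ge 1$.

\subsection{Sums over Cones}

\begin{lemma}
\label{lemma:approx}
For every $R \ge 1$, there is an even meromorphic function $f_R$ on $\Cb$ with the following properties.
\begin{enumerate}[(i)]
\item It is holomorphic and $O(V)$ on the disc $|z| \le (2 \kappa W R^\kappa)^{-1}$.
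\item For $\Re(z) > 0$ and $|z| \le 1$, we have $z^\nu \Theta(z) - f_R(z) \ll V e^{-R} \eta(z)^{\nu+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the dissection belonging to $R$. Choose a vector $\xi$ outside all hyperplanes spanned by facets of its cones. Let $\sigma^\pm$ be the set of $v$ such that $v \pm \epsilon \xi$ is interior to $\sigma$ for all small $\epsilon > 0$. Then the sets $\sigma^+$ partition $M \otimes \Rb$, and so do the sets $\sigma^-$ (cf.\ \cite{KV08}).

Write $\xi = \sum \xi_i u_i$ in the generators of $\sigma$. Let $\Pi^\pm_\sigma$ be the set of lattice points $\sum y_i u_i$ with $y_i \in [0,1)$ if $\pm \xi_i > 0$, and $y_i \in (0,1]$ otherwise. Condition (a) gives $\ell/2 \le \lambda_\sigma \le 2\ell$ on $\sigma \cap M$. Hence, for $\Re(z) > 0$,
$$
S_\sigma^\pm(z) := \sum_{v \in \sigma^\pm \cap M} e^{-z \lambda_\sigma(v)}
= \frac{\sum_{v \in \Pi_\sigma^\pm} e^{-z \lambda_\sigma(v)}}{\prod_i (1 - e^{-z \lambda_\sigma(u_i)})}.
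$$
The right side is meromorphic on $\Cb$. The map $v \mapsto u_1 + \dots + u_\nu - v$ exchanges $\Pi_\sigma^+$ and $\Pi_\sigma^-$, so $S_\sigma^+(-z) = (-1)^\nu S_\sigma^-(z)$. Therefore
\begin{equation}
\label{eq:fR}
f_R(z) := \frac{z^\nu}{2} \sum_\sigma \left( S_\sigma^+(z) + S_\sigma^-(z) \right)
\end{equation}
is even.

On the disc in (i), we have $|z \lambda_\sigma(u_i)| \le 1$ by (b). So $f_R$ is holomorphic there, and
$$
f_R(z) \ll \sum_\sigma \frac{\# \Pi_\sigma^+}{\prod_i \lambda_\sigma(u_i)} = f_R(0).
$$
For $0 < x \le 1$, we have $f_R(x) \le x^\nu \Theta(x/2) \le 2^\nu V$. Letting $x \to 0$ proves (i).

For (ii), put $x = \Re(z)$. If $v \in \sigma \cap M$, then
$$
|e^{-z \ell(v)} - e^{-z \lambda_\sigma(v)}| \le |z| e^{-R} \ell(v) e^{-x \ell(v)/2} \ll \eta(z) e^{-R} e^{-x \ell(v)/4}.
$$
Sum this over each of the two partitions and apply \eqref{eq:V}.
\end{proof}

\begin{rmk}
The number of cones does not enter these bounds. This matters because that number will be large when $X$ has a short geodesic.
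\end{rmk}

\subsection{Asymptotic Expansion}

\begin{prop}
\label{prop:expansion}
There are numbers $a_j \ll_j V W^j$, with $a_j = 0$ for odd $j$, such that for all $N \ge 1$, $\Re(z) > 0$ and $|z| \le 1$,
$$
z^\nu \Theta(z) = \sum_{0 \le j < N} a_j z^j + O_N\left( V (W|z|)^N \eta(z)^{\nu+1} \right).
$$
Moreover, $a_j$ is the limit of the $j$th Taylor coefficient of $f_R$ along a sequence $R \to \infty$.
\end{prop}

\begin{proof}
For an integer $p \ge 0$, put $R_p := 2^{p/(2\kappa)}$. Let $b_j(p)$ be the Taylor coefficients of $f_{R_p}$ at $0$, and put $T_p(z) := \sum_{j < 2N} b_j(p) z^j$. Choose $p_0 = p_0(\kappa)$ such that $2\kappa\, 2^{-p_0/2} \le \frac12$.

Suppose $p \ge p_0$ and $W|z| \le 2^{-p}$. Then the ratio of $|z|$ to the radius in Lemma \ref{lemma:approx}(i) is at most $2 \kappa\, 2^{-p/2}$. Cauchy's estimate gives $f_{R_p}(z) - T_p(z) \ll_N V 2^{-pN}$. Since $e^{-R_p} \ll_N 2^{-pN}$, part (ii) of the lemma yields
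\begin{equation}
\label{eq:Tp}
z^\nu \Theta(z) - T_p(z) \ll_N V 2^{-pN} \eta(z)^{\nu+1} \qquad (\Re(z) > 0,\ W|z| \le 2^{-p}).
\end{equation}
Hence $T_{p+1} - T_p \ll_N V 2^{-pN}$ on the interval $(0, 2^{-p-1}/W]$. All norms on polynomials of degree less than $2N$ are equivalent. After rescaling the interval, we obtain
$$
b_j(p+1) - b_j(p) \ll_N V W^j 2^{-p(N-j)} \qquad (j < 2N).
$$
The numbers $b_j(p)$ do not depend on $N$, and $N$ is arbitrary. So $b_j(p)$ has a limit $a_j$, and for every $A > 0$,
\begin{equation}
\label{eq:aj}
a_j - b_j(p) \ll_{j,A} V W^j 2^{-pA} \qquad (p \ge p_0).
\end{equation}
Cauchy's estimate at $p = p_0$ now gives $a_j \ll_j V W^j$. The odd $a_j$ vanish because each $f_R$ is even.

If $W|z| \le 2^{-p_0}$, choose $p$ with $2^{-p-1} < W|z| \le 2^{-p}$. Then the expansion follows from \eqref{eq:Tp} and \eqref{eq:aj}. If $W|z| > 2^{-p_0}$, then $z^\nu \Theta(z)$ and each term $a_j z^j$ are separately bounded by the error term, by \eqref{eq:V} and the bound for $a_j$.
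\end{proof}

\section{Zeta Function of Multicurves}
\label{sec:zeta}

In this section, we deduce the main theorems from the following statement about the length function of section \ref{subsec:DT}. Its proof is postponed to section \ref{sec:three}.

\begin{prop}
\label{prop:tame}
There are constants $\kappa$ and $C$, depending only on $g$ and $n$, such that for every non-empty $I$ the restriction of $\ell$ to $\Lambda_I$ is $(\kappa, W, V)$-tame. Here $W$ is given by \eqref{eq:W} and $V := C/(l_1 \cdots l_k)$.
\end{prop}

\subsection{Theta Function}
Apply Proposition \ref{prop:expansion} to each non-empty $I$ in \eqref{eq:Burnside}, with $2N + 2|I|$ in place of $N$. The term $I = \emptyset$ is constant. Since all the ranks are even, we obtain numbers $c_j(X)$, $j \ge -k$, such that
\begin{equation}
\label{eq:ThetaX}
\begin{split}
\Theta_X(z) - 1 &= \sum_{-k \le j < N} c_j(X) z^{2j} + O_N\left( V W^{2N+d} |z|^{2N} \eta(z)^{d+1} \right), \\
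c_j(X) &\ll_j V W^{2j+d}
\end{split}
\end{equation}
for $N \ge 1$, $\Re(z) > 0$ and $|z| \le 1$. The coefficients of an asymptotic expansion are unique, so the $c_j(X)$ do not depend on the pants decomposition.

\subsection{Main Theorems and Proofs}

\begin{thm}
\label{thm:main}
The function $\Gamma(s) Z_X(s)$ continues meromorphically to $\Cb$. Its only possible poles are simple poles at $s = -2j$ for $j \ge -k$, with residues $c_j(X)$. Hence $Z_X$ has at most simple poles at $2, 4, \dots, d$, is holomorphic elsewhere, and vanishes at the negative odd integers. For $-A \le \Re(s) \le d+1$ and $|\Im(s)| \ge 1$, we have
$$
Z_X(s) \ll_{X,A} |\Im(s)|^{d + 3/2 - \Re(s)}.
$$
\end{thm}

\begin{proof}
For $\Re(s) > d$ and $|\theta| < \pi/2$, termwise integration gives
$$
\Gamma(s) Z_X(s) = e^{i \theta s} \int_0^\infty \left( \Theta_X(y e^{i\theta}) - 1 \right) y^{s-1}\, dy.
$$
The integral over $y \ge 1$ is entire. For $\Re(s) \le d+1$, it is bounded by
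$$
\int_0^\infty (\Theta_X(y \cos \theta) - 1)\, y^{d}\, dy = \frac{\Gamma(d+1) Z_X(d+1)}{(\cos \theta)^{d+1}}.
$$
By \eqref{eq:ThetaX}, the integral over $y \le 1$ equals
$$
\sum_{-k \le j < N} \frac{c_j(X) e^{2ij\theta}}{s + 2j}
$$
plus a function that is holomorphic and $O_{X,N}((\cos \theta)^{-d-1})$ for $\Re(s) > 1 - 2N$. Taking $\theta = 0$ gives the continuation and the residues. The claims about poles and zeros of $Z_X$ follow, since $\Gamma(s)$ has no zeros and has simple poles at the non-positive integers.

For the bound, put $T = \Im(s)$ and take $\theta = \mathrm{sgn}(T)(\pi/2 - 1/|T|)$. This gives $\Gamma(s) Z_X(s) \ll_{X,A} e^{-\pi|T|/2} |T|^{d+1}$, and Stirling's formula finishes the proof.
\end{proof}

In particular, $c_{-j}(X) = (2j)!\, B_j(X)$ for $1 \le j \le k$, and $Z_X(-2j) = (2j)!\, c_j(X)$ for $j \ge 0$.

\begin{thm}
\label{thm:average}
The functions $B_j(X)$ for $1 \le j \le k$, and $Z_X(-2j)$ for $j \ge 0$, are continuous and integrable on $\Mc_{g,n}$. Their integrals are
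$$
\int_{\Mc_{g,n}} B_j(X)\, dX = p_j, \qquad \int_{\Mc_{g,n}} Z_X(-2j)\, dX = 0.
$$
\end{thm}

\begin{proof}
For fixed $z > 0$, the function $\Theta_X(z)$ is continuous in $X$, since nearby surfaces are bi-Lipschitz with constant close to $1$. The numbers $V$ and $W$ are bounded on compact subsets of $\Mc_{g,n}$. By \eqref{eq:ThetaX} and induction on $j$, each $c_j$ is then a locally uniform limit of continuous functions.

On a region \eqref{eq:Bers}, the estimates \eqref{eq:ThetaX} hold with the cuff lengths $l_i$ of that region. For every $A > 0$,
$$
\int V W^A \prod_i dl_i\, d\tau_i = C \int_{(0, L_0]^k} W^A\, dl_1 \cdots dl_k < \infty.
$$
So each $c_j$ is integrable, and the error term in \eqref{eq:ThetaX} has integral $O_N(z^{2N})$ for $0 < z \le 1$. We may therefore integrate \eqref{eq:ThetaX} and compare coefficients with \eqref{eq:average}.
\end{proof}

\begin{cor}
\label{cor:count}
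Let $\phi$ be a smooth, compactly supported function on $[0,\infty)$ that equals $1$ near $0$. Put $\tilde{\phi}(s) := \int_0^\infty \phi(x) x^{s-1} dx$. For every $A > 0$ and $L \ge 1$,
$$
\sum_{\gamma \neq 0} \phi\left( \frac{\ell_X(\gamma)}{L} \right) = \sum_{j=1}^k 2j\, \tilde{\phi}(2j) B_j(X) L^{2j} + Z_X(0) + O_{X,\phi,A}(L^{-A}).
$$
\end{cor}

\begin{proof}
The left side is the integral of $\frac{1}{2\pi i} \tilde{\phi}(s) Z_X(s) L^s$ over the line $\Re(s) = d+1$. The function $\tilde{\phi}$ continues to $\Cb$ and decays rapidly in vertical strips. Its only pole is at $0$, with residue $1$. By Theorem \ref{thm:main}, we can move the line to $\Re(s) = -A$.
\end{proof}

\subsection{Simple Closed Geodesics}
In this subsection, constants may depend on $X$. If $k = 1$, then any two distinct simple closed geodesics intersect. Hence $Z_X(s) = \zeta(s) \Zs_X(s)$, and Theorem \ref{thm:main} has the following consequence.

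\begin{cor}
\label{cor:simple}
On a once-punctured torus or a four-punctured sphere, $\Zs_X(s)$ continues meromorphically to $\Cb$. Apart from $s = 2$, its poles are among the zeros of $\zeta(s)$. It vanishes at $s = 1, -1, -3, \dots$.
\end{cor}

\begin{rmk}
On the modular torus, a Markov triple with largest entry $a$ corresponds to geodesics with $2\cosh(\ell/2) = 3a$ \cite{Coh55}. There are six of these for each triple except the first two. Since $\ell/2 = \log(3a) + O(a^{-2})$, the sum of $(\log 3a)^{-s}$ over Markov triples differs from $2^s \Zs_X(s)/6$ by an entire function. It is therefore also meromorphic on $\Cb$.
\end{rmk}

\begin{prop}
\label{prop:torus}
If $X$ is a once-punctured torus, then
$$
Z_X(0) = -\frac12 + \frac13 \sum_\gamma \frac{\log \coth(\ell_X(\gamma)/2)}{\ell_X(\gamma)},
$$
where $\gamma$ runs over the simple closed geodesics.
\end{prop}

\begin{proof}
The multicurves correspond to the pairs $\pm v$ in $H_1(X,\Zb) = \Zb^2$, and their length extends to a norm $\ell$ on $\Rb^2$ \cite{MR95}. So $2\Theta_X(z) - 1 = \sum_{v \in \Zb^2} e^{-z\ell(v)}$.

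Represent a basis $u, v$ of $\Zb^2$ by generators of $\pi_1(X)$ in $\mathrm{SL}_2(\Rb)$ with positive traces. Take the first to be diagonal with entries $e^{\pm \ell(u)/2}$, and let $a, b$ be the diagonal entries of the second. Their commutator has trace $-2$, which gives
\begin{equation}
\label{eq:trace}
ab = \coth^2 \tfrac{\ell(u)}{2}, \qquad 2\cosh \tfrac{\ell(v + ju)}{2} = a e^{j\ell(u)/2} + b e^{-j\ell(u)/2} \quad (j \in \Zb).
\end{equation}
Since $\ell$ is a norm, $\ell(v + yu) - y\ell(u)$ is non-increasing in $y$. By \eqref{eq:trace}, it tends to $2 \log a$ as $y \to \infty$.

Let $r$ be large, and let $u_1, \dots, u_P$ be the primitive vectors of sup norm at most $r$, in cyclic order. Two neighbours $u, v$ form a basis and satisfy $\ell(u) + \ell(v) \gg r$. The shorter one is within $O(1/r)$ of a positive multiple of the longer one. So $\ell(v+u) > \ell(v-u)$, which means $a > b$. Solving \eqref{eq:trace} with $j = 0$ for the larger root $a$, we find
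\begin{equation}
\label{eq:loga}
2 \log a = \ell(v) + O(e^{-\ell(u) - \ell(v)}) = \ell(v) + O(e^{-cr}).
\end{equation}
Thus, on the cone spanned by $u$ and $v$, the linear interpolation of $\ell$ has relative error $O(e^{-cr})$. With $r$ a large multiple of $R$, these cones satisfy Definition \ref{defn:tame}.

Write $\ell_i := \ell(u_i)$. The linear forms agree on common rays, so \eqref{eq:fR} becomes
$$
z^{-2} f_R(z) = 1 - \frac{P}{4} + \frac14 \sum_i \coth \frac{z \ell_i}{2} \coth \frac{z \ell_{i+1}}{2}.
$$
Its constant term is $1 - \frac{P}{4} + \frac{1}{12} \sum_i (\ell_{i-1} + \ell_{i+1})/\ell_i$. Define integers $n_i$ by $u_{i-1} + u_{i+1} = n_i u_i$. Then $\sum n_i = 3P - 12$. Indeed, this holds for the four unit vectors, and inserting the sum of two neighbours adds $3$ to both sides. Applying \eqref{eq:trace} and \eqref{eq:loga} to both neighbours of $u_i$ gives
$$
\ell_{i-1} + \ell_{i+1} = n_i \ell_i + 4 \log \coth(\ell_i/2) + O(e^{-cr}).
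$$
So the constant term is $\frac13 \sum_i \ell_i^{-1} \log \coth(\ell_i/2) + O(r^2 e^{-cr})$. By Proposition \ref{prop:expansion}, its limit is the constant term $2 Z_X(0) + 1$ of $2\Theta_X - 1$. Each geodesic is eventually counted twice, and the formula follows.
\end{proof}

\begin{rmk}
This gives an independent check of Theorem \ref{thm:average}. Normalize $\Mc_{1,1}$ to have volume $\pi^2/6$. By Mirzakhani's formula, the series in Proposition \ref{prop:torus} has integral $\int_0^\infty \log \coth(x/2)\, dx = \pi^2/4$. So $Z_X(0)$ has integral $-\frac{\pi^2}{12} + \frac{\pi^2}{12} = 0$.
\end{rmk}

\section{Three Length Estimates}
\label{sec:three}

It remains to prove Proposition \ref{prop:tame}. We return to the notation of section \ref{sec:prelim}, with constants independent of $X$. By $G$-invariance, we only need to consider points with all $m_i \ge 0$.

\subsection{Estimate 1}
We first show that the length is almost linear in a twist coordinate once the twist is long.

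\begin{lemma}
\label{lemma:long}
Let $y \ge 0$, and let $(m,t), (m,t') \in \Lambda$ differ only in the $i$th twist. Suppose that $t'_i \ge t_i \ge y m_i/l_i$ or $t'_i \le t_i \le -y m_i/l_i$. Then
$$
\ell(m,t') = \ell(m,t) + l_i |t'_i - t_i| + O(e^{-y} m_i).
$$
\end{lemma}

\begin{proof}
This is clear if $m_i = 0$, so let $m_i > 0$. We treat the first case. The second is proved in the same way with the direction of twisting reversed. Fix all coordinates except $t_i$, and put $H(t_i) := \ell(m,t) - l_i t_i$.

Cut the geodesic representative of $\gamma(m,t)$ at its $m_i$ crossings with $\alpha_i$, counted with multiplicity. Join each left end to the next right end along $\alpha_i$. This adds length $l_i$ and raises $t_i$ by one. Hence $H$ is non-increasing.

For a lower bound, let $X_\tau$ be obtained from $X$ by sliding the right side of $\alpha_i$ forward by $\tau \ge 0$. On $X_\tau$, the broken geodesic of $\gamma(m,t)$ has the same orthogeodesics, and each signed length $\delta$ on $\alpha_i$ becomes $\delta + \tau$. For an integer $q \ge 0$, sliding by $q l_i$ therefore has the same effect on the length as raising $t_i$ by $q m_i$. By the cosine formula \cite{Wol81, Ker83},
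$$
\frac{d}{d\tau} \ell_{X_\tau}(\gamma(m,t)) = \sum \cos \theta.
$$
The sum runs over the $m_i$ crossings, and $\theta$ is the angle between $\alpha_i$ and the geodesic, oriented from left to right.

At a given crossing, lift $\alpha_i$ to the imaginary axis, oriented upwards. If the lifted geodesic has endpoints $-a < 0 < b$, then $\cos \theta = (b-a)/(b+a)$. The endpoint $b$ lies behind the next lifted cuff on the right. If the orthogeodesic to that cuff has length $h$ and foot at height $e^{x}$, then the cuff has endpoints $e^x \tanh(h/2)$ and $e^x \coth(h/2)$. So $\log b = x + O(1)$ by \eqref{eq:h}. The same argument applies on the left, and gives $\log(b/a) = \delta + \tau + O(1)$.

By \eqref{eq:delta}, we have $\delta \ge y - 2L_0$. Hence $1 - \cos \theta \le 2a/b \ll e^{-y-\tau}$. Integrating over $0 \le \tau \le q l_i$, we get
$$
H(t_i + q m_i) \ge H(t_i) - O(e^{-y} m_i)
$$
uniformly in $q$. Choose $q$ with $t_i + q m_i \ge t'_i$, and use that $H$ is non-increasing.
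\end{proof}

\begin{cor}
\label{cor:V}
For every $I$ and $0 < x \le 1$, we have
$$
\sum_{v \in \Lambda_I} e^{-x \ell(v)} \ll \frac{x^{-2|I|}}{l_1 \cdots l_k}.
$$
\end{cor}

\begin{proof}
Lemma \ref{lemma:long} with $y = 0$ and initial twist $0$ gives $\ell(m,t) \ge l_i |t_i| - O(m_i)$ for each $i$. Together with \eqref{eq:lower}, this shows that $\ell(m,t) \gg \sum_i (m_i + l_i |t_i|)$. Now sum the geometric series and use $l_i \le L_0$.
\end{proof}

\subsection{Estimate 2}
Next we restrict each twist to one full turn. Let $K$ be the cone of points $(m,w) \in \Rb^k \times \Rb^k$ with $0 \le w_i \le m_i$ for all $i$. For $q \in \Zb^k$ and $(m,w) \in K \cap \Lambda$, put
$$
\ell_q(m,w) := \ell(m,t), \qquad t_i := q_i m_i + w_i.
$$
The \emph{height} of an integral linear form in $(m,w)$ is the largest absolute value of its coefficients.

\begin{lemma}
\label{lemma:bounded}
There is a constant $C_0$ with the following property. Let $r \ge 1$ be an integer and let $q \in \Zb^k$. Suppose that no integral linear form of height at most $C_0 r$ takes both positive and negative values on a subset $\sigma \subset K$. Then there is a linear form $\lambda$ such that
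$$
\ell_q(m,w) = \lambda(m,w) + O(e^{-cr} |m|) \qquad \text{on } \sigma \cap \Lambda.
$$
The constants do not depend on $q$.
\end{lemma}

\begin{proof}
On $K$, the equation $m_i = 0$ forces $t_i = 0$. So no component is a cuff, and Lemma \ref{lemma:boxes} applies.

Label the endpoints $0, \dots, m_i - 1$ on each side of $\alpha_i$ by the half-integers $\frac12, \dots, m_i - \frac12$. The left endpoint with label $x$ is joined to the right endpoint with label $x + w_i - \epsilon m_i$, for a unique \emph{carry} $\epsilon \in \{0,1\}$. The signed length of this segment is $(q_i + \epsilon) l_i$ plus the difference of the positions of its two feet in $(0, l_i)$.

Follow an oriented arc $\beta$ through the next $j$ crossings. Its \emph{itinerary} of length $j$ is the list of the $j+1$ oriented orthogeodesics that it follows, together with the $j$ carries. For fixed $X$ and $q$, the itinerary determines the lengths of the orthogeodesics and the signed lengths between them. It therefore determines the $j+2$ lines in Lemma \ref{lemma:boxes} up to orientation-preserving isometry. Thus $F_j(\beta)$ is a function $F(\omega)$ of the itinerary $\omega$ alone, independent of $(m,w)$.

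Let $N_\omega(m,w)$ be the number of oriented arcs with itinerary $\omega$. Lemma \ref{lemma:boxes} gives
$$
\ell_q(m,w) = \frac12 \sum_{\omega} F(\omega) N_\omega(m,w) + O(e^{-cr}|m|),
$$
where $\omega$ runs over the finitely many itineraries of length at most $r$. It remains to show that each of these $N_\omega$ is linear on $\sigma \cap \Lambda$.

The labels of the endpoints at a given foot are the half-integers in an interval, which may be empty. The ends of this interval are sums of boundedly many arc numbers. Following an orthogeodesic maps one such interval onto another by $x \mapsto \pm x + \varphi$. Here the sign is fixed, and $\varphi$ is a linear form in the arc numbers with bounded integral coefficients. Crossing $\alpha_i$ with carry $\epsilon$ maps $x$ to $x \pm (w_i - \epsilon m_i)$.

Compose these maps in the order prescribed by $\omega$. An arc with initial label $x$ has itinerary $\omega$ exactly when each successive image of $x$ lies in the interval of the prescribed foot. Each such condition has the form $\psi^-_a < x < \psi^+_a$. The $\psi_a^\pm$ are linear forms in $m$, $w$ and the arc numbers, with integral coefficients of size $O(r)$. They take integral values, so
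$$
N_\omega = \max\Big( 0,\ \min_a \psi_a^+ - \max_a \psi_a^- \Big).
$$
Now let $C_0$ be large. By \eqref{eq:arcs} and the hypothesis on $\sigma$, the arc numbers agree on $\sigma$ with linear forms in $m$ whose coefficients are bounded and lie in $\frac12 \Zb$. Twice the difference of any two of the $\psi_a^\pm$ then agrees on $\sigma$ with an integral form of height at most $C_0 r$. It therefore does not change sign on $\sigma$. Hence each maximum and minimum above is attained by a single form on all of $\sigma$, and $N_\omega$ is linear there.
\end{proof}

\subsection{Estimate 3}
We now assemble the dissection and bound the lengths of its generators.

\begin{proof}[Proof of Proposition \ref{prop:tame}]
Condition \eqref{eq:V} is Corollary \ref{cor:V}. Given $R \ge 1$, put $r := \lceil C_1 R \rceil$ for a large constant $C_1$, and put $Q_i := \lceil r/l_i \rceil$. It suffices to dissect the part of $\Lambda_I \otimes \Rb$ where all $m_i \ge 0$, and then to apply $G$.

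For $i \in I$, divide the half-plane $m_i \ge 0$ into the inner sectors
$$
q_i m_i \le t_i \le (q_i + 1) m_i \qquad (-Q_i \le q_i < Q_i)
$$
and the two outer sectors $\pm t_i \ge Q_i m_i$. Choose one sector for each $i \in I$, and let $J \subset I$ be the set of indices where it is outer. For $i \in I \setminus J$, write $t_i = q_i m_i + w_i$. For $i \in J$, write $t_i = \pm(Q_i m_i + y_i)$, and put $q_i := \pm Q_i$ and $w_i := 0$. For $i \notin I$, put $q_i = w_i = 0$.

In these coordinates, the product of the sectors is $K' \times \Rb_{\ge 0}^J$. Here $K'$ is the face of $K$ where $w_i = 0$ for $i \in J$ and $m_i = 0$ for $i \notin I$. Applying Lemma \ref{lemma:long} once for each $i \in J$ gives
\begin{equation}
\label{eq:split}
\ell(m,t) = \ell_q(m,w) + \sum_{i \in J} l_i y_i + O(e^{-r}|m|).
\end{equation}

Cut $K'$ along the kernels of all integral forms of height at most $C_0 r$ that do not vanish identically on it. The pieces are pointed polyhedral cones. By Cramer's rule, their extremal rays are spanned by integral vectors with entries $O(r^d)$. Doubling these vectors puts them in $\Lambda$. Triangulate each piece without adding new rays, and take products with $\Rb_{\ge 0}^J$. As the choice of sectors varies, we obtain the required simplicial cones.

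By Lemma \ref{lemma:bounded} and \eqref{eq:split}, the function $\ell$ differs from a linear form by $O((e^{-r} + e^{-cr})|m|)$ on the lattice points of each cone. By \eqref{eq:lower}, this is at most $e^{-R} \ell$ if $C_1$ is large enough. This proves (a).

Finally, a generator of $\Rb_{\ge 0}^J$ is a cuff, so it has length at most $L_0$. A generator coming from $K'$ has $|m| \ll r^d$ and $l_i |t_i| \le l_i Q_i m_i \ll r m_i$. By \eqref{eq:upper}, its length is $O((W + r) r^d) = O(W R^{d+1})$. This proves (b), with $\kappa$ depending only on $g$ and $n$.
\end{proof}

\end{document}
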